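\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title[Greenberg's generalized conjecture for $p$-extensions]
{Greenberg's generalized conjecture for $p$-extensions of cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{conj}{Conjecture}
\newtheorem*{defn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Nm}{\mathbf{N}}

\begin{document}

\begin{abstract}
Let $p\geq 5$ be a prime number which is regular or less than $1000$, and let $F$ be any
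number field whose Galois closure over $\Q$ has $p$-power degree. We prove Greenberg's
generalized conjecture for $p$ and $F(\mu_{p^n})$ as soon as no prime congruent to $1$
modulo $p^{n+1}$ ramifies in $F$, hence for all large $n$. Nothing is assumed about the
class group of $F$ or the number of ramified primes. For $p=2$ we prove the conjecture for
$F(\mu_{3\cdot 2^n})$, where $F$ is any constructible number field and $n$ exceeds an
explicit bound, and there is a similar result for $p=3$. In each case we find a
$\Z_p^2$-extension whose unramified Iwasawa module is finitely generated over $\Z_p$.
The results are unconditional. The proof uses the $p$-adic six exponentials theorem.
\end{abstract}
\maketitle

\section{Introduction}\label{In}

Fix a prime number $p$. For an algebraic extension $F$ of $\Q$, we write $X_F$ for the
Galois group of the maximal unramified abelian pro-$p$ extension of $F$. If $K$ is a number
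field and $\widetilde K$ is the compositum of its $\Z_p$-extensions, then $X_{\widetilde K}$
is a finitely generated torsion module over the regular local ring
$\Z_p[[\Gal(\widetilde K/K)]]$ (\cite{Gr73}). Greenberg predicted that it is much smaller
than a general torsion module.

\begin{conj}[{\cite[Conjecture 3.5]{Gr01}}, Greenberg's generalized conjecture (GGC)]
For all $p$ and $K$, the module $X_{\widetilde K}$ is pseudo-null; that is, its annihilator
lies in no prime ideal of height at most one.
\end{conj}

The weak form of the conjecture (weak GGC) asks only that $X_{\widetilde K}$, if non-zero,
have a non-zero pseudo-null submodule. Murakami \cite{Mu} proved it for imaginary quadratic
fields in which an odd $p$ splits, under hypotheses on their one-variable Iwasawa modules.
The known criteria for GGC itself also require information on the class group of $K$ or on
related groups. The purpose of this paper is to prove the full conjecture for a large class of
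fields, abelian or not, about whose class groups nothing is assumed.

We call a finite extension $K/k$ a \emph{$p$-extension} if its Galois closure has $p$-power
degree over $k$. A \emph{$p$-unit} of $k$ is a unit of $\mathcal O_k[1/p]$. The primes $p$
in our first theorem are the following.

\begin{defn}
Let $p$ be odd, and let $\cG$ be the Galois group of the maximal extension of $\Q(\mu_p)$
unramified outside $p$. We say that $p$ \emph{satisfies} (C) if
$H^2(\cG,\mu_p^{\otimes 2})$ is spanned by the cup products $p\cup(1-\zeta)$ of Kummer
classes, where $\zeta$ runs over the primitive $p$-th roots of unity.
\end{defn}

This cohomology group is $\mathrm{Cl}(\Q(\mu_p))\otimes\mu_p$, so every odd regular prime
satisfies (C). By a theorem of Sharifi \cite[Section 5]{Sh07}, so does every odd prime
$p<1000$.

\begin{thm}\label{odd}
Let $p\geq5$ be a prime satisfying {\rm(C)}, for example a regular prime or a prime less
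than $1000$. Let $F$ be any $p$-extension of $\Q$, and let $n\geq1$ be such that no prime
$\ell\equiv1 \bmod p^{n+1}$ ramifies in $F$. Then {\rm GGC} holds for $p$ and
$F(\mu_{p^n})$.
\end{thm}

The $2$-extensions of $\Q$ are the constructible number fields, that is, the fields reached
from $\Q$ by successive square roots.

\begin{thm}\label{two}
$(1)$ Let $F$ be any constructible number field, and let $n\geq3$ be such that no prime
$\ell$ with $\ell^2\equiv1\bmod 2^{n+1}$ ramifies in $F$. Then {\rm GGC} holds for $p=2$
and $F(\mu_{3\cdot2^n})$.

$(2)$ Let $F$ be any $3$-extension of $\Q$, and let $n\geq2$ be such that no prime
$\ell\equiv1\bmod 3^{n}$ ramifies in $F$. Then {\rm GGC} holds for $p=3$ and
$F(\mu_{7\cdot3^n})$.
\end{thm}

For a given $F$, the condition on $n$ holds for all large $n$. The modules in question are
far from trivial. Already for cyclic $F$ of degree $p$ and $n=1$, the number of generators of
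$X_{\widetilde K}$ in Theorem \ref{odd} is unbounded (Proposition \ref{big}).

Both theorems are special cases of the next one. We write $k_\infty^c$ for the cyclotomic
$\Z_p$-extension of $k$, and $\Nm\fl$ for the absolute norm of a prime $\fl$.

\begin{thm}\label{main}
Let $p$ be a prime number and $k$ a CM-field which is Galois over $\Q$. Let $S$ be a finite
set of prime numbers different from $p$, and $T$ the set of primes of $k$ above $S$. Assume
the following:

{\rm(i)} No prime in $T$ is fixed by complex conjugation.

{\rm(ii)} At most one $\ell\in S$ has fewer than four primes of $k$ above it.

{\rm(iii)} One of the following holds.
\begin{itemize}
\item[(R)] The field $k$ has only one prime above $p$, its class number is prime to $p$, and
for each $\fl\in T$ some $p$-unit of $k$ is not a $p$-th power modulo $\fl$.
\item[(I)] The prime $p$ is odd and satisfies {\rm(C)}, $k=\Q(\mu_{p^n})$ with $n\geq1$, and
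$\Nm\fl\not\equiv1\bmod p^{n+1}$ for each $\fl\in T$.
\end{itemize}
Then there is a $\Z_p^2$-extension $L/k$ containing $k_\infty^c$ with the following property.
For every $p$-extension $K/k$ unramified outside $S\cup\{p\}$, the module $X_{KL}$ is
finitely generated over $\Z_p$, and {\rm GGC} holds for $p$ and $K$.
\end{thm}

Theorem \ref{main} is a two-variable counterpart of Iwasawa's theorem \cite{Iw73} that the
vanishing of the cyclotomic $\mu$-invariant ascends in $p$-extensions. His argument uses the
fact that every prime is finitely decomposed in $k_\infty^c$. In a $\Z_p^2$-extension this
fails for every prime not above $p$. Each tamely ramified prime $\fl$ may then contribute,
modulo $p$, a whole divisor $g_\fl-1=0$, where $g_\fl$ is its Frobenius element.

Two ideas remove these divisors. The first is that a single prime contributes nothing, once
a suitable unit is a non-residue modulo it. A root of unity serves for this purpose high in
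the cyclotomic tower. The second is that the divisors of different primes have no common
component, so that the primes can be treated one at a time. This is a transcendence
statement, and we deduce it from the $p$-adic six exponentials theorem.

The finiteness obtained in the proof has further consequences. Part (2) below gives the
pseudo-nullity predicted by Conjecture B of Coates and Sujatha \cite{CS} for the extension
$L/k$. With $p=2$ and $k=\Q(\mu_{3\cdot2^n})$ for large $n$, it applies to every elliptic
curve over $\Q$ with a rational point of order two.

\begin{cor}\label{cons}
Let $L$ and $K$ be as in Theorem \ref{main}.

$(1)$ Every $\Z_p$-extension of $K$ contained in $KL$ has $\mu$-invariant zero, and the
$\lambda$-invariants of these $\Z_p$-extensions are bounded.

$(2)$ Let $A$ be an abelian variety over $k$ with good reduction outside $S\cup\{p\}$, such
that $k(A[p])/k$ is a $p$-extension. Then the Pontryagin dual of the fine Selmer group of
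$A[p^\infty]$ over $L$ is finitely generated over $\Z_p$.
\end{cor}

We now describe earlier work. Minardi \cite{Mi} proved GGC for imaginary quadratic fields of
class number prime to $p$. Itoh \cite{It} and Fujii \cite{Fu17} extended this to CM-fields in
which $p$ splits completely, assuming also that the cyclotomic Iwasawa invariants of the
maximal real subfield vanish. Murakami \cite{Mu} deduced GGC from his theorem when a certain
characteristic ideal is prime. More recent criteria are in \cite{NQD,Ya1,Ya2}. After work of
McCallum \cite{Mc} and McCallum--Sharifi \cite{MS}, Sharifi \cite{Sh08} proved GGC for
$\Q(\mu_p)$ with $p<1000$; this is the case $F=\Q$, $n=1$ of Theorem \ref{odd}. Marshall
\cite{Ma} treated the fields $\Q(\mu_{p^n})$ for a class of irregular primes. Fujii
\cite{Fu21} constructed, for every $p$, an infinite family of imaginary abelian fields with
$X_{\widetilde K}$ non-zero and pseudo-null. Ozaki and Saito \cite{OS} constructed real cyclic
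fields of degree $p$, with class groups of large $p$-rank, which satisfy the conjecture; there
the ramified primes are chosen one after another by Chebotarev's theorem.

The closest antecedent of Theorem \ref{main} is the theory of primitive ramification of
Gras--Jaulent \cite{GJ} and Movahhedi--Nguyen Quang Do \cite{MN}. It requires the Frobenius
elements of all tamely ramified primes to be linearly independent modulo $p$, and so allows at
most $r_2(k)+1$ such primes. We need only pairwise independence over $\Z_p$, which places no
bound on their number. Several of our tools are classical. The proof of Proposition
\ref{regular} is Iwasawa's argument in \cite{Iw56}. The passage from a smaller multiple
$\Z_p$-extension to a larger one goes back to Minardi \cite{Mi}. The use of cup products with
$p$ in Section \ref{irr} follows Sharifi \cite{Sh07,Sh08}. Tamely ramified Iwasawa modules
are studied in \cite{IMO}, and transcendence theory is applied to Frobenius elements in
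$\Z_p$-extensions in \cite{Em,Shi}.

Our method needs the roots of unity, or the unit condition in (R). It does not settle GGC or
weak GGC for imaginary quadratic fields themselves, nor Greenberg's conjecture for the
totally real fields $F$ in Theorem \ref{odd}.

The paper is organized as follows. Section \ref{Pre} contains notation and an ascent lemma.
In Section \ref{Dec} we study the Frobenius elements of the primes in $T$, construct $L$, and
state two finiteness assertions (A) and (B). These are proved in Sections \ref{A} and
\ref{B}, and Theorem \ref{main} and Corollary \ref{cons} are deduced from them. Theorems
\ref{odd} and \ref{two} are proved in Section \ref{Pf}. Section \ref{Ex} gives examples.

\section{Preliminary}\label{Pre}

\subsection{}
Until the end of Section \ref{B}, we keep the notation and hypotheses of Theorem \ref{main}.
In both cases (R) and (I), the field $k$ has a single prime above $p$. The inertia field of
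this prime in $\widetilde k/k$ is unramified over $k$, hence finite over $k$. Therefore
$\widetilde k$ has only finitely many primes above $p$, and so do its subfields and their
finite extensions.

Let $F$ be an algebraic extension of $k$, and let $T_0\subset T$. We denote by $Y_{T_0}(F)$
the Galois group of the maximal abelian extension of $F$ of exponent dividing $p$ which is
unramified outside the primes above $T_0$, and in which all primes above $p$ split completely.
Its Pontryagin dual $Y_{T_0}(F)^\vee$ is the direct limit of the groups $Y_{T_0}(F')^\vee$,
where $F'$ runs over the finite extensions of $k$ in $F$. Thus $Y_{T_0}(F)$ is finite if the
orders of the $Y_{T_0}(F')$ are bounded on a cofinal family.

Suppose that $F/k$ is finite, and put
\[
V_F=\{x\in F^\times \mid \ord_v(x)\equiv0 \bmod p \text{ for all finite } v\nmid p\}
/F^{\times p}.
\]
Let $U_v$ be the unit group of the completion $F_v$. Class field theory gives an exact
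sequence
\begin{equation}\label{cft}
V_F\longrightarrow\bigoplus_{v\mid T_0}U_v/U_v^p\longrightarrow Y_{T_0}(F)
\longrightarrow Y_\emptyset(F)\longrightarrow0 .
\end{equation}
The first map sends $x$ to its classes in $U_vF_v^{\times p}/F_v^{\times p}\cong U_v/U_v^p$.
Each of these groups has order at most $p$.

\subsection{}
For a compact module $M$ over a profinite group $H$, we write $M_H$ for the module of
coinvariants. The following lemma lets us move up a tower.

\begin{lem}\label{ascent}
Let $F$ be an algebraic extension of $k$ with finitely many primes above $p$. Let $F'/F$ be a
Galois extension unramified outside $T_0$ and $p$, whose group $H$ is a finitely generated
abelian pro-$p$ group. If $Y_{T_0}(F)$ is finite, then $Y_{T_0}(F')_H$ is finite, and $X_{F'}$
is finitely generated over $\Z_p[[H]]$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the maximal extension of $F$ unramified outside $T_0$ and $p$. Then
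$Y_{T_0}(F)^\vee$ is the group of classes in $H^1(\Gal(\mathcal F/F),\F_p)$ which are locally
trivial above $p$, and likewise for $F'$. Let $W$ be the group of classes in
$H^1(\Gal(\mathcal F/F),\F_p)$ whose restriction to $F'$ lies in $Y_{T_0}(F')^\vee$. The
global and local inflation-restriction sequences give injections
\[
\mathrm{Coker}\bigl(W\to (Y_{T_0}(F')^\vee)^H\bigr)\hookrightarrow H^2(H,\F_p),\qquad
W/Y_{T_0}(F)^\vee\hookrightarrow\bigoplus_{w\mid p}H^1(H_w,\F_p).
\]
Here $w$ runs over the primes of $F$ above $p$, and $H_w\subset H$ is the decomposition group.
Both targets are finite. Hence $(Y_{T_0}(F')^\vee)^H$ is finite, and so is its dual
$Y_{T_0}(F')_H$.

It follows that $Y_\emptyset(F')_H$ is finite. The kernel of the surjection
$X_{F'}/pX_{F'}\to Y_\emptyset(F')$ is topologically generated by the decomposition groups of
the primes above $p$. These are cyclic and form finitely many $H$-orbits. So
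$(X_{F'}/pX_{F'})_H$ is finite, and the topological Nakayama lemma gives the second assertion.
\end{proof}

\subsection{}
We write $\log$ for the $p$-adic logarithm. A unit of $\overline{\Q}_p$ with logarithm zero is
a root of unity. The only result from transcendence theory that we use is the following.

\begin{thm}[The $p$-adic six exponentials theorem, \cite{La,Se}]\label{six}
Let $x_1,x_2\in\mathbb C_p$ be linearly independent over $\Q$, and let
$y_1,y_2,y_3\in\mathbb C_p$ be linearly independent over $\Q$. Suppose that
$|x_iy_j|_p<p^{-1/(p-1)}$ for all $i,j$. Then at least one of the six numbers $\exp(x_iy_j)$
is transcendental.
\end{thm}

\section{The decomposition of the tame primes}\label{Dec}

Put $G=\Gal(\widetilde k/k)$. It is a free $\Z_p$-module of rank at least $r_2(k)+1\geq2$. In
this section we write it additively. For a prime $\fl\nmid p$ of $k$, let $g_\fl\in G$ be its
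Frobenius element. A bar denotes complex conjugation, which is central in $\Gal(k/\Q)$. Let
$h$ be the class number of $k$. We choose a generator $\pi_\fl$ of $\fl^h$ and put
\[
\alpha_\fl=\pi_\fl/\overline{\pi_\fl},\qquad\text{so that}\qquad
(\alpha_\fl)=(\fl/\overline{\fl})^h .
\]

\begin{lem}\label{chars}
There is a continuous homomorphism $\varphi_0:G\to\Q_p$ with $\varphi_0(g_\fl)=\log\Nm\fl$
for all $\fl\nmid p$. For each embedding $\sigma:k\to\overline{\Q}_p$, there is a continuous
homomorphism $\varphi_\sigma:G\to\overline{\Q}_p$ with
$\varphi_\sigma(g_\fl)=\log\sigma(\alpha_\fl)$ for all $\fl\nmid p$.
\end{lem}

\begin{proof}
For $\varphi_0$ take the logarithm of the cyclotomic character. For a fractional ideal
$\mathfrak a$ prime to $p$, write $\mathfrak a^h=(a)$ and put
$\varphi_\sigma(\mathfrak a)=\log\sigma(a/\overline a)$. This is well defined, because
$\varepsilon/\overline\varepsilon$ is a root of unity for every unit $\varepsilon$ of a
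CM-field. The values lie in the logarithm of the unit group of a local field, which is a free
$\Z_p$-module $M$ of finite rank. For each $i$ there is a $j$ such that
$\varphi_\sigma((x))\in p^iM$ whenever $x\equiv1\bmod p^j$. By class field theory,
$\varphi_\sigma$ therefore comes from a continuous homomorphism
$\Gal(\overline{\Q}/k)\to M$ which is unramified outside $p$. Since $M$ is torsion-free, it
factors through $G$.
\end{proof}

\begin{prop}\label{indep}
If $\fl$ and $\fl'$ are distinct primes in $T$, then $g_\fl$ and $g_{\fl'}$ are linearly
independent over $\Z_p$.
\end{prop}

\begin{proof}
Suppose not. Both $\log\Nm\fl$ and $\log\Nm\fl'$ are non-zero. Applying $\varphi_0$, we find
that $g_{\fl'}=sg_\fl$ in $G\otimes_{\Z_p}\Q_p$, where $s=\log\Nm\fl'/\log\Nm\fl$. Hence
\begin{equation}\label{prop}
\log\Nm\fl'=s\log\Nm\fl,\qquad
\log\sigma(\alpha_{\fl'})=s\log\sigma(\alpha_\fl)\quad\text{for all }\sigma .
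\end{equation}
Let $\ell$ and $\ell'$ be the prime numbers below $\fl$ and $\fl'$.

Suppose first that $\ell=\ell'$. Since $k/\Q$ is Galois, we have $s=1$. By (\ref{prop}),
$\alpha_{\fl'}/\alpha_\fl$ is a root of unity, so that
$\fl\,\overline{\fl'}=\fl'\,\overline{\fl}$. This is impossible, as $\fl\neq\fl'$ and, by (i),
$\fl\neq\overline\fl$.

Suppose next that $\ell\neq\ell'$. Then $s$ is irrational. By (ii) and symmetry, we may assume
that $k$ has at least four primes above $\ell$. Choose $\tau\in\Gal(k/\Q)$ with
$\tau\fl\notin\{\fl,\overline\fl\}$, fix an embedding $\sigma$, and put
\[
z_1=\log\Nm\fl,\qquad z_2=\log\sigma(\alpha_\fl),\qquad z_3=\log\sigma(\tau\alpha_\fl).
\]
These numbers are linearly independent over $\Q$. Indeed, if $a_1z_1+a_2z_2+a_3z_3=0$ with
$a_j\in\Z$, then $(\Nm\fl)^{a_1}\alpha_\fl^{a_2}(\tau\alpha_\fl)^{a_3}$ is a root of unity.
Multiplying it by its complex conjugate gives $a_1=0$. The valuations at $\fl$ and $\tau\fl$
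then give $a_2=a_3=0$.

By (\ref{prop}) for $\sigma$ and $\sigma\tau$, each of the six numbers $z_j$, $sz_j$ has the
form $\log\beta$, where $\beta$ is algebraic and a unit of $\overline{\Q}_p$. For large $e$,
the number $\exp(p^e\log\beta)$ is $\beta^{p^e}$ times a root of unity, and so is algebraic.
This contradicts Theorem \ref{six} with $(x_1,x_2)=(1,s)$ and $y_j=p^ez_j$.
\end{proof}

To choose $L$ in case (I), we need the following well-known fact.

\begin{lem}\label{rootp}
For odd $p$, the field $\Q(\mu_p,\sqrt[p]{p})$ lies in a $\Z_p$-extension of $\Q(\mu_p)$.
\end{lem}

\begin{proof}
Let $\mathfrak X$ be the Galois group of the maximal abelian pro-$p$ extension of $\Q(\mu_p)$
unramified outside $p$, and let $\omega$ be the Teichm\"uller character. The group
$\Gal(\Q(\mu_p,\sqrt[p]{p})/\Q(\mu_p))$ is a quotient of the $\omega$-eigenspace of
$\mathfrak X$. The $\omega$-eigenspace of the $p$-class group is trivial
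(\cite[Proposition 6.16]{Wa}). That of the principal local units is $\mu_p\times\Z_p$, and
that of the $p$-completed global units is $\mu_p$. By class field theory, the
$\omega$-eigenspace of $\mathfrak X$ is isomorphic to $\Z_p$.
\end{proof}

Fix a surjection $\chi:G\to\Z_p$ which cuts out $k_\infty^c$. Fix also a homomorphism
$\eta_0:G\to\Z_p$ such that $\chi$ and $\eta_0$ are linearly independent modulo $p$. In case
(I), we require that $\eta_0\bmod p$ cut out $k(\sqrt[p]{p})$. This is possible by Lemma
\ref{rootp}, since $\sqrt[p]{p}$ does not lie in the abelian extension $k_\infty^c$ of $\Q$.

\begin{prop}\label{choice}
There is a homomorphism $\eta:G\to\Z_p$ with $\eta\equiv\eta_0\bmod p$ such that, for any
distinct $\fl,\fl'\in T$, the images of $g_\fl$ and $g_{\fl'}$ under
$(\chi,\eta):G\to\Z_p^2$ generate a $\Z_p$-submodule of finite index.
\end{prop}

\begin{proof}
The condition for the pair $\fl,\fl'$ is that $\eta$ does not vanish at
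$\chi(g_{\fl'})g_\fl-\chi(g_\fl)g_{\fl'}$. This element is non-zero by Proposition
\ref{indep}, because $\chi(g_\fl)\neq0$. Finitely many hyperplanes cannot cover the open set
$\eta_0+p\,\mathrm{Hom}(G,\Z_p)$.
\end{proof}

We fix such an $\eta$. The map $(\chi,\eta)$ is surjective, and we define $L$ to be the fixed
field of its kernel. It is a $\Z_p^2$-extension of $k$ containing $k_\infty^c$. Put
$\Gamma=\Gal(L/k)$, written multiplicatively, and $\Omega=\F_p[[\Gamma]]$. From now on $g_\fl$
denotes the Frobenius element in $\Gamma$.

\begin{lem}\label{inertia}
Let $\fl\in T_0\subset T$. The closed subgroup of $Y_{T_0}(L)$ generated by the inertia groups
of the primes above $\fl$ is a cyclic $\Omega$-module killed by $g_\fl-1$.
\end{lem}

\begin{proof}
The ramification is tame, so the inertia group of a prime of $L$ above $\fl$ has order at most
$p$. It is stable under $g_\fl$, which acts trivially on it because $\Gamma$ is a pro-$p$
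group. The other inertia groups above $\fl$ are its conjugates under $\Gamma$.
\end{proof}

Theorem \ref{main} will follow from the two assertions below.
\begin{itemize}
\item[(A)] $Y_{T_0}(L)$ is finite for every $T_0\subset T$ with at most one element.
\item[(B)] $Y_T(KL)$ is finite for every $p$-extension $K/k$ unramified outside $S\cup\{p\}$.
\end{itemize}
Hypothesis (iii) gives (A), and Proposition \ref{choice} leads from (A) to (B).

\section{Proof of the assertion (A)}\label{A}

\subsection{Regular case}

\begin{prop}\label{regular}
Assume {\rm(R)}. If $T_0\subset T$ has at most one element, then $Y_{T_0}(L)=0$.
\end{prop}

\begin{proof}
We have $Y_\emptyset(k)=0$, since $p\nmid h$. The classes of $p$-units lie in $V_k$, so the
first map in (\ref{cft}) is surjective for $F=k$. Hence $Y_{T_0}(k)=0$.

Let $M/L$ be the extension with Galois group $Y_{T_0}(L)$. Then $M/k$ is Galois with a pro-$p$
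group $P$. Let $D\subset P$ be the decomposition group of a prime above $p$. If $D\neq P$,
then $D$ lies in an open normal subgroup of index $p$. Its fixed field is a cyclic extension
of $k$ of degree $p$ in which the unique prime above $p$ splits, and which is unramified
outside $T_0$. This contradicts $Y_{T_0}(k)=0$. So $D=P$. On the other hand
$D\cap\Gal(M/L)=1$, because the primes above $p$ split completely in $M/L$. Hence $M=L$.
\end{proof}

\subsection{Irregular case}\label{irr}

In this subsection we assume (I). We fix a primitive $p$-th root of unity and use it to
identify $\mu_p$ with $\F_p$. For a number field $F\supset\mu_p$, let $\cG_F$ be the Galois
group of its maximal extension unramified outside $p$, and put $H^i(F)=H^i(\cG_F,\F_p)$. We
use the following standard facts (\cite[Chapter VIII, \S3]{NSW}).
\begin{itemize}
\item $\cG_F$ has $p$-cohomological dimension at most two, and the groups $H^i(F)$ are finite.
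\item $H^1(F)=V_F$, and corestriction on $H^1$ is the norm.
\item $Y_\emptyset(F)\cong\mathrm{Cl}(\mathcal O_F[1/p])\otimes\F_p$ injects into $H^2(F)$.
The injection is bijective if $F$ has only one prime above $p$.
\end{itemize}
Put $k_j=\Q(\mu_{p^j})$ for $j\geq1$, so that $k=k_n$.

\begin{lem}\label{cup}
Let $j\geq1$, let $\zeta$ be a primitive $p^j$-th root of unity, and let $u=p\zeta^t$ with
$t\in\Z$. Then the map $H^1(k_j)\to H^2(k_j)$, $x\mapsto u\cup x$, is surjective, and
$u\cup\zeta=0$.
\end{lem}

\begin{proof}
For $a$ prime to $p$, the element $1-\zeta^a$ is the norm of a $p$-unit of $k_{j+1}$, and
$\zeta$ is a $p$-th power in $k_{j+1}$. The projection formula gives
$\zeta\cup(1-\zeta^a)=0$. Since $p=\prod_a(1-\zeta^a)$, we get $\zeta\cup p=0$. Also
$\zeta\cup\zeta=0$, as $p$ is odd. Thus $u\cup\zeta=0$, and the image of our map contains the
span $C$ of the classes $p\cup(1-\zeta^a)$.

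The space $C$ is stable under the $p$-group $\Gal(k_j/k_1)$. By the projection formula and
(C), corestriction maps $C$ onto $H^2(k_1)$. Since the cohomological dimension is at most two,
corestriction identifies $H^2(k_1)$ with the $\Gal(k_j/k_1)$-coinvariants of $H^2(k_j)$.
Nakayama's lemma gives $C=H^2(k_j)$.
\end{proof}

\begin{lem}\label{bock}
Let $F\supset\mu_p$ be a number field, and $N/F$ a cyclic extension of degree $q=p^m>1$
unramified outside $p$. Let $F(\sqrt[p]{u})$ be its subextension of degree $p$. Suppose that
cup product with $u$ maps $H^1(F)$ onto $H^2(F)$. Then $H^2(N)\cong H^2(F)$, and every
$x\in V_F$ with $u\cup x=0$ is the norm of an element of $V_N$.
\end{lem}

\begin{proof}
Write $R=\F_p[\Gal(N/F)]=\F_p[Z]/(Z^q)$, where $1+Z$ generates the Galois group. By Shapiro's
lemma $H^i(N)=H^i(\cG_F,R)$, and corestriction is induced by $R\to R/ZR=\F_p$. Put
$B=H^2(\cG_F,R)$. The functor $H^2(\cG_F,-)$ is right exact on finite $p$-primary modules, so
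$H^2(\cG_F,R/Z^iR)=B/Z^iB$ for every $i$.

The connecting map $H^1(F)\to H^2(F)$ of the sequence
\[
0\longrightarrow ZR/Z^2R\longrightarrow R/Z^2R\longrightarrow\F_p\longrightarrow0
\]
is cup product with a non-zero multiple of $u$. It is surjective, so $B/Z^2B\to B/ZB$ is
injective. Hence $ZB=Z^2B$, and so $ZB=0$. This gives $H^2(N)=B=B/ZB=H^2(F)$.

Since $ZR\cong R/Z^{q-1}R$, the projection $ZR\to ZR/Z^2R$ induces on $H^2$ the map
$B/Z^{q-1}B\to B/ZB$, which is bijective. Therefore the connecting map of
$0\to ZR\to R\to\F_p\to0$ on $H^1(F)$ has the same kernel as cup product with $u$. That kernel
is the image of $H^1(N)$.
\end{proof}

\begin{prop}\label{empty}
Assume {\rm(I)}. Then $Y_\emptyset(L)$ is finite.
\end{prop}

\begin{proof}
Let $M_m/k$ be the extension cut out by $\eta\bmod p^m$. The field $L$ is the union of the
fields $k_jM_m$ with $j\geq n$ and $m\geq1$. The extension $k_jM_m/k_j$ is cyclic of degree
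$p^m$, and its first layer is $k_j(\sqrt[p]{p})$. By Lemmas \ref{cup} and \ref{bock},
\[
\#Y_\emptyset(k_jM_m)\leq\#H^2(k_jM_m)=\#H^2(k_j)=\#(\mathrm{Cl}(k_j)\otimes\F_p).
\]
The last number is bounded independently of $j$, because the cyclotomic $\mu$-invariant of
$\Q(\mu_p)$ vanishes (\cite{FW}, \cite[Proposition 13.23]{Wa}).
\end{proof}

\begin{prop}\label{oneprime}
Assume {\rm(I)}. Then $Y_{\{\fl\}}(L)$ is finite for every $\fl\in T$.
\end{prop}

\begin{proof}
Let $\zeta$ be a primitive $p^n$-th root of unity. Since $\Nm\fl\not\equiv1\bmod p^{n+1}$,
the element $\zeta$ is not a $p$-th power modulo $\fl$, and $\chi(g_\fl)\in\Z_p^\times$. Put
\[
\theta=\eta-\frac{\eta(g_\fl)}{\chi(g_\fl)}\,\chi ,
\]
and let $N\subset L$ be the $\Z_p$-extension of $k$ cut out by $\theta$, with layers $N_m$.
Then $\fl$ splits completely in $N$, and $g_\fl$ is a topological generator of $\Gal(L/N)$.
Moreover $N_1=k(\sqrt[p]{p\zeta^t})$ for some $t\in\Z$.

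Let $m\geq1$. By Lemmas \ref{cup} and \ref{bock}, we have $H^2(N_m)\cong H^2(k)$, and there is
an $x\in V_{N_m}$ whose norm is $\zeta$. As $\fl$ splits completely, the module
$Q=\bigoplus_{v\mid\fl}U_v/U_v^p$ attached to $N_m$ is free of rank one over the local ring
$\F_p[\Gal(N_m/k)]$. The norm identifies its coinvariants with $U_\fl/U_\fl^p$, which is
generated by $\zeta$. So the image of $x$ generates $Q$ as a module, and $V_{N_m}\to Q$ is
surjective. By (\ref{cft}),
\[
\#Y_{\{\fl\}}(N_m)=\#Y_\emptyset(N_m)\leq\#H^2(k).
\]
Hence $Y_{\{\fl\}}(N)$ is finite.

Put $Y=Y_{\{\fl\}}(L)$. Lemma \ref{ascent} for $L/N$ shows that $Y/(g_\fl-1)Y$ is finite. By
Lemma \ref{inertia}, $g_\fl-1$ kills the kernel of $Y\to Y_\emptyset(L)$. This kernel has
finite index by Proposition \ref{empty}, so $(g_\fl-1)Y$ is finite as well. Thus $Y$ is
finite.
\end{proof}

Propositions \ref{regular}, \ref{empty} and \ref{oneprime} prove (A).

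\section{Proof of the assertion (B)}\label{B}

We first treat $K=k$.

\begin{prop}\label{many}
The group $Y_T(L)$ is finite.
\end{prop}

\begin{proof}
By (A), we may assume that $T$ has at least two elements. Put $Y=Y_T(L)$. It is finitely
generated over $\Omega$, by Lemma \ref{inertia} and the finiteness of $Y_\emptyset(L)$. For
$\fl\in T$, put
\[
f_\fl=\prod_{\fl'\in T,\ \fl'\neq\fl}(g_{\fl'}-1)\in\Omega .
\]
The kernel of $Y\to Y_{\{\fl\}}(L)$ is generated by the inertia groups above the primes
$\fl'\neq\fl$. It is killed by $f_\fl$ by Lemma \ref{inertia}, and it has finite index by (A).
So $f_\fl Y$ is finite. If $J$ is the ideal generated by all the $f_\fl$, it follows that $JY$
is finite.

Let $\mathfrak P$ be a prime ideal of $\Omega$ containing $J$. Then $\mathfrak P$ contains
$g_\fl-1$ for some $\fl\in T$. Since it contains $f_\fl$, it also contains $g_{\fl'}-1$ for
some $\fl'\neq\fl$. By Proposition \ref{choice}, the ring
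\[
\Omega/(g_\fl-1,\,g_{\fl'}-1)=\F_p\bigl[\Gamma/\overline{\langle g_\fl,g_{\fl'}\rangle}\bigr]
\]
is finite, so $\mathfrak P$ is the maximal ideal. Hence $\Omega/J$ is finite, and so is $Y/JY$.
Therefore $Y$ is finite.
\end{proof}

\begin{prop}\label{allK}
The assertion {\rm(B)} holds.
\end{prop}

\begin{proof}
Every subgroup of a finite $p$-group is subnormal. So there is a chain
$k=K_0\subset K_1\subset\dots\subset K_r=K$ of cyclic extensions of degree $p$. Each extension
$K_{i+1}L/K_iL$ is unramified outside $T$ and $p$, and its group $H$ has order $1$ or $p$. If
$Y_T(K_iL)$ is finite, then $Y_T(K_{i+1}L)_H$ is finite by Lemma \ref{ascent}. By Nakayama's
lemma, $Y_T(K_{i+1}L)$ is then finitely generated over the finite ring $\F_p[H]$. The assertion
follows from Proposition \ref{many} by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (B) and Lemma \ref{ascent} with $F=F'=KL$, the module $X_{KL}$ is finitely generated over
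$\Z_p$.

The field $KL$ is a $\Z_p^2$-extension of $K$, so it lies in $\widetilde K$. Write
$\Gal(\widetilde K/K)\cong\Z_p^d$. Then $H=\Gal(\widetilde K/KL)$ is isomorphic to
$\Z_p^{d-2}$. By (B) and Lemma \ref{ascent} for $\widetilde K/KL$, the module
$X_{\widetilde K}$ is finitely generated over $\Z_p[[H]]$.

Put $\Lambda=\Z_p[[\Gal(\widetilde K/K)]]$. The ring
$\Lambda/\mathrm{Ann}_\Lambda(X_{\widetilde K})$ embeds as a module in a finite direct sum of
copies of $X_{\widetilde K}$. It is therefore finite over $\Z_p[[H]]$, and has Krull dimension
at most $d-1$. Since $\Lambda$ is a regular local ring of dimension $d+1$, no prime ideal of
height at most one contains the annihilator. Thus $X_{\widetilde K}$ is pseudo-null.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cons}]
(1) Let $N\subset KL$ be a $\Z_p$-extension of $K$. The cokernel of $X_{KL}\to X_N$ is a
quotient of $\Gal(KL/N)\cong\Z_p$. Hence $X_N$ is finitely generated over $\Z_p$, of rank at
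most $\mathrm{rank}_{\Z_p}X_{KL}+1$.

(2) Let $\mathcal F$ be the maximal extension of $k$ unramified outside $T$ and $p$. For
$k\subset F\subset\mathcal F$, the fine Selmer group $R(F)$ consists of the classes in
$H^1(\Gal(\mathcal F/F),A[p^\infty])$ which are locally trivial above $T$ and $p$. Put
$L'=L(A[p])\subset\mathcal F$. The kernel of $R(L)\to R(L')$ lies in the finite group
$H^1(\Gal(L'/L),A(L')[p^\infty])$. By Nakayama's lemma, it suffices to show that $R(L')[p]$ is
finite.

Every element of $R(L')[p]$ comes from a homomorphism $\Gal(\mathcal F/L')\to A[p]$ whose
restriction at each prime $w\mid p$ lies in the image of the finite group
$A(L'_w)[p^\infty]\otimes\F_p$. There are finitely many such $w$. The homomorphisms whose
restrictions at all of them vanish form the group $\mathrm{Hom}(Y_T(L'),A[p])$. This is finite
by (B) for $K=k(A[p])$.
\end{proof}

\begin{rem}\label{four}
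Hypothesis (ii) was used only to obtain the third number $z_3$ in Proposition \ref{indep}. The
$p$-adic four exponentials conjecture asserts that Theorem \ref{six} holds with two numbers
$y_j$ in place of three, and it would make (ii) unnecessary. That conjecture follows from the
algebraic independence of $p$-adic logarithms, of which a proof has been announced by OpenAI
(see \cite[Introduction]{Shi}). None of our results depends on this.
\end{rem}

\section{Proof of Theorems \ref{odd} and \ref{two}}\label{Pf}

Let $F$ be a $p$-extension of $\Q$, and let $S$ be the set of primes $\ell\neq p$ which ramify
in $F$. Every $\ell\in S$ satisfies $\ell\equiv1\bmod p$. Indeed, its inertia group in the
Galois closure is a non-trivial $p$-group which embeds in $\F_{\ell^f}^\times$, where $f$ is a
power of $p$; and $\ell^f\equiv\ell\bmod p$.

For any $k$, the compositum $K=Fk$ is a $p$-extension of $k$ unramified outside $S\cup\{p\}$.
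So it suffices to verify the hypotheses of Theorem \ref{main} for the relevant cyclotomic field
$k$. Below, $\fl$ is a prime of $k$ above $\ell\in S$, and $f$ is its residue degree.

\begin{proof}[Proof of Theorem \ref{odd}]
Take $k=\Q(\mu_{p^n})$. Each $\ell\in S$ splits completely in $\Q(\mu_p)$, which has degree at
least four. This gives (i) and (ii). Put $v=\ord_p(\ell-1)$, so that $1\leq v\leq n$. Then
$f=p^{n-v}$ and $\ord_p(\ell^f-1)=n$. Hence (I) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
We use the fact that the class number stays prime to $p$ in a Galois $p$-extension in which at
most one place ramifies (\cite[Theorem 10.4]{Wa}).

(1) Take $k=\Q(\mu_{3\cdot2^n})$. The prime $2$ is inert in $\Q(\mu_3)$, which has class number
one, and it is totally ramified in $k/\Q(\mu_3)$. So $k$ has one prime above $2$ and odd class
number.

Put $v=\ord_2(\ell^2-1)$, so that $3\leq v\leq n$. Then $\ell\not\equiv\pm1\bmod2^n$, and
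$\ell$ has order $2^{n-v+1}$ modulo $2^n$. As this order is even, $f=2^{n-v+1}$, also when
$\ell=3$. Hence $\ord_2(\ell^f-1)=n$, so a primitive $2^n$-th root of unity is not a square
modulo $\fl$. This gives (R).

The element $-1$ is not a square in the $2$-group $(\Z/2^n\Z)^\times$. It is therefore a power
of $\ell$ only if $\ell\equiv-1\bmod 2^n$, which is not the case. This gives (i). Finally,
$\Gal(k/\Q)$ has order $2^n$ and exponent $2^{n-2}$. For $\ell\neq3$ the decomposition group is
cyclic, so its index is at least four. This gives (ii).

(2) Take $k=\Q(\mu_{7\cdot3^n})$. Since $3$ is a primitive root modulo $7$ and $\Q(\mu_{21})$
has class number one (\cite[Theorem 11.1]{Wa}), the field $k$ has one prime above $3$ and class
number prime to $3$. Put $v=\ord_3(\ell-1)$, so that $1\leq v\leq n-1$. Then $\ord_3(f)=n-v$
and $\ord_3(\ell^f-1)=n$. So a primitive $3^n$-th root of unity is not a cube modulo $\fl$,
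and (R) holds.

Each $\ell\in S$ splits in $\Q(\mu_3)$, which gives (i). The group $\Gal(k/\Q)$ has order
$12\cdot3^{n-1}$ and exponent $2\cdot3^{n-1}$. Hence every $\ell\neq7$ in $S$ has at least six
primes above it, which gives (ii).
\end{proof}

\begin{rem}
Let $p\equiv1\bmod4$ satisfy (C), and let $F$ be any $p$-extension of the maximal real subfield
of $\Q(\mu_p)$. Then GGC holds for $p$ and $F(\mu_{p^n})$ for all large $n$. Indeed, as above,
a prime of the real subfield which is tamely ramified in $F$ has norm congruent to $1$ modulo
$p$, so it splits in $\Q(\mu_p)$. The prime number below it has odd order modulo $p$, and hence
at least four prime divisors in $\Q(\mu_p)$. This gives (i) and (ii). Condition (I) holds for
large $n$, because every prime is finitely decomposed in $\Q(\mu_{p^\infty})$.
\end{rem}

\section{Numerical examples}\label{Ex}

We first check that the modules in Theorem \ref{odd} can be large.

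\begin{prop}\label{big}
Let $p$ be odd, and let $F$ be a cyclic field of degree $p$ whose conductor is a product of $t$
distinct primes $\ell_i\equiv1\bmod p$. Put $K=F(\mu_p)$. Then $X_{\widetilde K}$ needs at
least $t-1$ generators over $\Z_p[[\Gal(\widetilde K/K)]]$.
\end{prop}

\begin{proof}
Let $F^*$ be the compositum of the subfields of degree $p$ of the fields $\Q(\mu_{\ell_i})$.
Then $F^*K/K$ is unramified, with group $(\Z/p\Z)^{t-1}$. Complex conjugation acts trivially on
$\Gal(F^*K\cap\widetilde K/K)$. Leopoldt's conjecture holds for the maximal real subfield of
the abelian field $K$ (\cite{Br}), so $F^*K\cap\widetilde K$ lies in $K_\infty^c$. Since
$K_\infty^c/K$ is totally ramified above $p$, we get $F^*K\cap\widetilde K=K$. Hence
$X_{\widetilde K}$ has the quotient $\Gal(F^*\widetilde K/\widetilde K)\cong(\Z/p\Z)^{t-1}$,
on which $\Gal(\widetilde K/K)$ acts trivially.
\end{proof}

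Taking all $\ell_i\not\equiv1\bmod p^2$, we obtain fields of the fixed degree $p(p-1)$ to which
Theorem \ref{odd} applies, with $t$ as large as we like.

\begin{ex}
Let $p=5$. None of the primes $11,31,41,61,71$ is congruent to $1$ modulo $25$. So GGC holds
for $F(\mu_{5^n})$, for all $n\geq1$ and every $5$-extension $F$ of $\Q$ unramified outside
$\{5,11,31,41,61,71\}$. If $F$ is a cyclic quintic field of conductor
$11\cdot31\cdot41\cdot61\cdot71$ and $K=F(\mu_5)$, the pseudo-null module $X_{\widetilde K}$
needs at least four generators.
\end{ex}

\begin{ex}
The prime $p=37$ is irregular and satisfies (C). The primes $149$, $223$ and $593$ are
congruent to $1$ modulo $37$, but not modulo $37^2$. So GGC holds for $F(\mu_{37^n})$, for all
$n\geq1$ and every $37$-extension $F$ of $\Q$ unramified outside $\{37,149,223,593\}$.
\end{ex}

\begin{ex}
By Theorem \ref{two} with $n=3$, GGC holds for $p=2$ and every constructible number field
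containing $\mu_{24}$ in which no prime $\ell\equiv\pm1\bmod8$ ramifies. For every square-free
$d>0$, it holds for $\Q(\sqrt{-d},\mu_{3\cdot2^n})$ as soon as $n\geq3$ and $2^n>d+1$.
\end{ex}

\begin{ex}
Case (R) of Theorem \ref{main} does not require $\mu_p\subset k$, and so gives results with no
hypothesis such as (C). Let $k=\Q(\mu_5)$, which has class number one, and let $p$ be any prime
congruent to $\pm2$ modulo $5$. Let $S$ be any finite set of primes $\ell\equiv1\bmod5p$ such
that $p$ is not a $p$-th power modulo $\ell$. Then GGC holds for $p$ and every $p$-extension of
$k$ unramified outside $S\cup\{p\}$.
\end{ex}

\end{document}
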